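\documentclass{article}

\usepackage{amsmath,amssymb,latexsym}

\newcommand{\demph}[1]{\textbf{\textup{#1}}}
\newcommand{\done}{\hfill\ensuremath{\Box}}
\newenvironment{proof}{\begin{trivlist}\item\textbf{Proof}\ }{\end{trivlist}}
\newcommand{\reals}{\mathbb{R}}
\newcommand{\complexes}{\mathbb{C}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\adj}{\operatorname{adj}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\mean}{\operatorname{mean}}
\newcommand{\Res}{\mathrm{Res}}
\newcommand{\Lie}{\mathcal{L}}
\newcommand{\pair}[2]{\langle #1, #2 \rangle}

\newtheorem{thm}{Theorem}[section]
\newtheorem{propn}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\newtheorem{preexample}[thm]{Example}
\newenvironment{example}{\begin{preexample}\upshape}{\end{preexample}}

\title{Torsion as the value of a divergent product:\\
a counterexample to Fried's conjecture}
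\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\sloppy

\maketitle

\begin{abstract}
A unitary character of a negatively curved manifold gives rise to a divergent
product over the closed geodesics, which can be evaluated by continuing the
Ruelle zeta function to zero.  Fried's conjecture predicts that for an acyclic
character, the answer is the Reidemeister torsion.  We show that this is
false.  Every closed oriented hyperbolic $3$-manifold with first Betti number
$1$ carries real-analytic metrics, arbitrarily close to the hyperbolic one,
for which the prediction fails at some acyclic character of finite order.
\end{abstract}

\section{Introduction}
\label{sec:intro}

Can the torsion of a manifold be found by multiplying over its closed
geodesics?

For a circle $\gamma$ with a nontrivial unitary character $\chi$, the torsion
is $|1 - \chi(\gamma)|$.  A negatively curved manifold has infinitely many
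primitive closed geodesics, and the product of the factors $1 - \chi(\gamma)$
diverges.  One therefore inserts a variable, forming
\begin{equation} \label{eq:zeta}
\zeta(s) = \prod_{\gamma \text{ primitive}}
\bigl(1 - \chi(\gamma) e^{-s\ell_\gamma}\bigr),
\end{equation}
and continues analytically to $s = 0$.  Fried proved that in constant
curvature this procedure returns the torsion.  The assertion that it does so
in variable negative curvature is known as Fried's conjecture.

A finite model shows what could go wrong.  Berger and Leinster~\cite{BL} sum
the divergent series that ought to give the Euler characteristic of a finite
category.  If $N$ is the matrix counting the arrows, their sum is the value at
$u = 0$ of
\[
\frac{\text{sum of the entries of } \adj(N - uI)}{\det(N - uI)}.
\]
When $\det N \neq 0$, this is the Euler characteristic.  When numerator and
denominator both vanish at $0$, it is a ratio of higher coefficients, and they
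observe that it can then be finite but wrong.  Let us put a parameter into
their Example~4.5:
\[
N_\tau =
\begin{pmatrix}
2 & 2 & 2 \\
2 & 2 + \tau & 2 \\
2 & 8 & 5
\end{pmatrix},
\qquad
\det N_\tau = 6\tau.
\]
The sum is $1/2$ for every $\tau \neq 0$.  At $\tau = 0$, a zero and a pole
pass through the origin together, at different speeds, and the sum is $1/3$.

We will make the same thing happen to $\zeta$.  Take a closed oriented
hyperbolic $3$-manifold with first Betti number $1$.  Deform its metric
conformally, with parameter $\tau$, and deform the trivial character through
unitary characters $\chi_\theta$.  Near $s = 0$, the zeta function
$\zeta_{\tau, \theta}$ turns out to be a cubic polynomial divided by a linear
one, up to a nonvanishing factor.  The pole passes through the origin along a
curve $\tau = \tau_*(\theta)$ (\S\ref{sec:local}).

For small $\theta \neq 0$ the character $\chi_\theta$ is acyclic, and so has a
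torsion $T(\chi_\theta) > 0$.  Off the curve, Fried's formula is correct
(\S\ref{sec:positive}).  On the curve it is not (\S\ref{sec:negative}):
\[
\frac{|\zeta_{\tau, \theta}(0)|}{T(\chi_\theta)}
=
\begin{cases}
1 & \text{if } \tau \neq \tau_*(\theta), \\
O(\theta^2) & \text{if } \tau = \tau_*(\theta).
\end{cases}
\]

\subsubsection*{Background: Fried's conjecture}

Let $\Sigma$ be a closed connected oriented Riemannian manifold of negative
sectional curvature, and let $M$ be its unit cosphere bundle.  Closed
geodesics are always oriented, and $\ell_\gamma$ is the length of $\gamma$.
Given a character $\chi \colon \pi_1(M) \to U(1)$, the
product~(\ref{eq:zeta}) converges when $\operatorname{Re} s$ is large.  It
extends meromorphically to $\complexes$ \cite{GLP, DZ}, and the extension is
the \demph{Ruelle zeta function}.  For a unitary representation of higher
rank, each factor is replaced by a determinant.

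Call $\chi$ \demph{acyclic} if $H^*(M; \chi) = 0$.  Then $M$ has a
\demph{Reidemeister torsion} $T(\chi)$, a positive number independent of the
metric.  \demph{Fried's conjecture} states that for acyclic $\chi$, the
function $\zeta$ is holomorphic at $0$ and
\begin{equation} \label{eq:fried}
|\zeta(0)| = T(\chi).
\end{equation}
Fried~\cite{F86} proved this for hyperbolic $\Sigma$.  Conventions for torsion
differ by inversion, and we use the one in which his theorem takes the
form~(\ref{eq:fried}).  He proposed the extension to real-analytic contact
flows in~\cite{F87}, and to variable negative curvature in~\cite{F95}.  See
the introduction of~\cite{DGRS} for the history.

\subsubsection*{Related work}

The conjecture has a version for locally symmetric spaces, proved by Moscovici
and Stanton~\cite{MS} and Shen~\cite{Sh}.  For Anosov flows on $3$-manifolds,
including geodesic flows of surfaces, there are the theorems of
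S\'anchez-Morgado~\cite{SM} and of Dang, Guillarmou, Rivi\`ere and
Shen~\cite{DGRS}.  The latter authors also prove~(\ref{eq:fried}) for flows
close to the geodesic flow of a hyperbolic $3$-manifold, where `close' depends
on the representation.  Chaubet and Dang~\cite{CD} modify $\zeta(0)$ by a
finite-dimensional torsion, obtaining a quantity that is invariant under
deformations of a contact Anosov flow.  I know of no earlier counterexample
to~(\ref{eq:fried}).

The closest work is that of Ceki\'c, Delarue, Dyatlov and
Paternain~\cite{CDDP}.  They show that for the trivial character, which is not
acyclic, the order of vanishing of $\zeta$ at $0$ can change when a hyperbolic
metric is perturbed.  Their theorem is an essential input here, as is the
deformation theorem of~\cite{DGRS}.  What is added is the description of
$\zeta$ when metric and character vary together, and its evaluation by the
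method of~\cite{BL} at the points where the denominator vanishes.

\section{The zeta function near zero}
\label{sec:local}

Here we state the analytic results that we quote, and use them to reduce
$\zeta$ to a rational function with four coefficients.

Throughout, $(\Sigma, g)$ is a closed connected oriented hyperbolic
$3$-manifold with $b_1(\Sigma) = 1$.  Fix a nonzero real harmonic $1$-form
$\omega$ with integer periods, and a function $b \in C^\infty(\Sigma; \reals)$.
For small real $\tau$ and $\theta$, put
\[
g_\tau = e^{2\tau b} g,
\qquad
\chi_\theta(\gamma) = \exp\Bigl(-i\theta \int_\gamma \omega\Bigr).
\]
The metric $g_\tau$ is negatively curved.  Write $\zeta_{\tau, \theta}$ for
the zeta function of $g_\tau$ and $\chi_\theta$.

Let $\alpha$ be the canonical contact form on the unit cosphere bundle $M$ of
$g$.  We pull back $b$ and $\omega$ to $M$ without changing notation.  After
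rescaling the fibres, the geodesic flow of $g_\tau$ is the flow on $M$ of the
Reeb field $X_\tau$ of $\alpha_\tau = e^{\tau b}\alpha$.  Put $X = X_0$.  All
these flows preserve the same rank $4$ bundle $\xi = \ker\alpha$, so we have
operators
\[
P_k = P_k(\tau, \theta) = \Lie_{X_\tau} + i\theta\,\omega(X_\tau)
\qquad (0 \leq k \leq 4)
\]
on sections of the fixed bundles $\Lambda^k \xi^* \otimes \complexes$.  For
each $\tau$, restriction to $\xi$ identifies the $k$-forms annihilated by
$\iota_{X_\tau}$ with these sections.

Let $E_u^*, E_s^* \subseteq T^*M$ be the annihilators of the weak unstable and
weak stable bundles of the flow.  A \demph{resonant state} of $P_k$ at $s \in
\complexes$ is a distributional section with wavefront set in $E_u^*$ that is
killed by some power of $P_k + s$.  These states form a space of finite
dimension $m_k(s)$.  If $m_k(s) > 0$ then $s$ is a \demph{resonance}, of
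\demph{multiplicity} $m_k(s)$.  Using $E_s^*$ instead of $E_u^*$, at $s =
\theta = 0$, gives the \demph{coresonant states}.  The same definitions apply
to any vector bundle to which the flow lifts linearly.

For a closed geodesic $\gamma$, not necessarily primitive, let
$\ell_\gamma^\sharp$ be its primitive length and $\Phi_\gamma$ its linearized
Poincar\'e map.  Given a function $w$ of $\gamma$, growing at most
exponentially in $\ell_\gamma$, define
\[
D[w](s) = \exp\Bigl( - \sum_\gamma \frac{\ell_\gamma^\sharp}{\ell_\gamma}\,
\chi_\theta(\gamma)\, w(\gamma)\, e^{-s\ell_\gamma} \Bigr)
\]
for large $\operatorname{Re} s$.  Thus $D[w + w'] = D[w]\,D[w']$ and
$\zeta_{\tau, \theta} = D[1]$.

\begin{fact}[\cite{GLP, DZ, DG}] \label{fact:entire}
Suppose that the flow lifts linearly to a smooth complex vector bundle, with
monodromy $H_\gamma$ around $\gamma$.  Then $D[\tr H_\gamma / |\det(I -
\Phi_\gamma)|]$ extends to an entire function.  Its zeros, with multiplicity,
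are the resonances on that bundle.
\end{fact}

In particular, the function
\[
D_k = D\bigl[\tr \Lambda^k\Phi_\gamma / |\det(I - \Phi_\gamma)|\bigr]
\]
is entire and vanishes to order $m_k(s)$ at $s$.  Since $\Phi_\gamma$ is
symplectic, $D_k = D_{4 - k}$.  Since the unstable bundle is orientable of
rank $2$, the number $\det(I - \Phi_\gamma) = \sum (-1)^k \tr
\Lambda^k\Phi_\gamma$ is positive.  Hence
\begin{equation} \label{eq:ratio}
\zeta_{\tau, \theta} = \frac{D_0^2\, D_2}{D_1^2}.
\end{equation}
Reversing a geodesic conjugates $\chi_\theta(\gamma)$, and preserves both
$\ell_\gamma$ and the characteristic polynomial of $\Phi_\gamma$.  So each
$D_k$ is even in $\theta$ and real for real $s$.

Fix $r \in (0, 1)$ such that when $\tau = \theta = 0$, no $P_k$ has a
resonance with $0 < |s| \leq r$.  By \demph{the disc} we mean $\{|s| \leq r\}$.

\begin{fact}[\cite{Bon}; see also {\cite[\S 4]{CDDP}}] \label{fact:smooth}
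For small $(\tau, \theta)$, there are no resonances on the boundary of the
disc.  The finite-rank spectral projector $\Pi_k(\tau, \theta)$ for the
resonances of $P_k$ in the disc depends smoothly on $(\tau, \theta)$, as does
the restriction of $P_k$ to its range.
\end{fact}

The references construct anisotropic Sobolev spaces, independent of $\tau$, on
which perturbation theory applies.  The term $i\theta\,\omega(X_\tau)$ is
multiplication by a smooth function.  It is therefore a bounded operator of
norm $O(\theta)$ on these spaces, and is absorbed into the resolvent by a
Neumann series.

\begin{fact}[{\cite[Theorem~2 and \S 6]{DGRS}}] \label{fact:dgrs}
Fix $\theta$.
\begin{enumerate}
\item[(a)] If a circle in $\complexes$ passes through no resonance of any
$P_k(\tau_1, \theta)$, then $\zeta_{\tau, \theta} \to \zeta_{\tau_1, \theta}$
uniformly on that circle as $\tau \to \tau_1$.
\item[(b)] The function $\tau \mapsto \zeta_{\tau, \theta}(0)$ is locally
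constant on the open set of $\tau$ for which $0$ is not a resonance of any
$P_k(\tau, \theta)$.
\end{enumerate}
\end{fact}

(In~\cite{DGRS}, resonances are taken on all differential forms.  This gives
the same set, by the invariant splitting of $\Lambda^k T^*M$ into
$\Lambda^k\xi^*$ and $\alpha_\tau \wedge \Lambda^{k - 1}\xi^*$.)

Next come the results of Ceki\'c, Delarue, Dyatlov and Paternain, specialized
to $b_1(\Sigma) = 1$.  Let $\Res$ and $\Res_*$ be the spaces of resonant and
coresonant states of $P_1(0, 0)$ at $0$.  Since $E_u^* \cap E_s^* = 0$, we may
define
\[
\pair{v}{u_*} = \int_M \alpha \wedge d\alpha \wedge v \wedge u_*
\]
for $u_* \in \Res_*$ and any distributional $1$-form $v$ with wavefront set in
$E_u^*$.  This depends only on $v|_\xi$.

\begin{fact}[{\cite[Theorem~1 and \S\S 2--5]{CDDP}}] \label{fact:cddp}
\mbox{}
\begin{enumerate}
\item[(a)] When $\tau = \theta = 0$, the multiplicities $m_0(0)$, $m_1(0)$,
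$m_2(0)$ are $1$, $2$, $4$.  The spaces $\Res$ and $\Res_*$ are killed by
$\Lie_X$, and in each of them the closed forms make up a line.  The pairing
between them is nondegenerate, and $\pair{\Pi_1 v}{u_*} = \pair{v}{u_*}$.
\item[(b)] There is a dense open set $\mathcal{O} \subseteq C^\infty(\Sigma;
\reals)$ such that every $b \in \mathcal{O}$ has the following two properties.
First,
\[
\int_M b\, \alpha \wedge du \wedge du_* \neq 0
\]
whenever $u \in \Res$ and $u_* \in \Res_*$ are both non-closed.  Second, for
all small $\tau \neq 0$, the function $\zeta_{\tau, 0}$ vanishes at $0$ to
order $4 - b_1(\Sigma) = 3$.
\end{enumerate}
\end{fact}

From now on we assume that $b \in \mathcal{O}$.

The last result that we quote concerns the hyperbolic metric.  Write
$\ell_\gamma + i\phi_\gamma$ for the complex length of $\gamma$, and put $p =
p_\gamma = e^{-\ell_\gamma - i\phi_\gamma}$.  Let $\nabla = d +
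i\theta\,\omega\wedge{}$, a flat unitary connection, and let $\Delta_\theta =
\nabla^*\nabla$ be its Laplacian on functions on $(\Sigma, g)$.

\begin{fact}[{\cite[Chapter~3]{BO}}] \label{fact:selberg}
For $\tau = 0$, the Selberg zeta function $Z = D[\,|1 - p|^{-2}]$ is entire,
and $Z(s) = 0$ whenever $s(2 - s)$ is an eigenvalue of $\Delta_\theta$.
\end{fact}

For small $\theta$, the lowest eigenvalue $\lambda(\theta)$ of $\Delta_\theta$
is simple, and is an even analytic function of $\theta$.  As $\omega$ is
coclosed, $\Delta_\theta 1 = \theta^2|\omega|^2$, so $\lambda(\theta) =
\theta^2 \|\omega\|_{L^2}^2/\vol(\Sigma) + O(\theta^4)$.  Define $\varepsilon =
\varepsilon(\theta)$ to be the small root of $\varepsilon(2 - \varepsilon) =
\lambda(\theta)$.  Then
\begin{equation} \label{eq:epsilon}
\varepsilon = c\,\theta^2 + O(\theta^4),
\qquad \text{where} \quad
c = \frac{\|\omega\|_{L^2}^2}{2\vol(\Sigma)} > 0.
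\end{equation}

We now begin the argument.  Let $q_k(s)$ be the monic polynomial whose roots
are the resonances of $P_k(\tau, \theta)$ in the disc.  By
Facts~\ref{fact:smooth} and~\ref{fact:cddp}(a), the polynomials $q_0$, $q_1$,
$q_2$ have degrees $1$, $2$, $4$, and their coefficients are smooth in $(\tau,
\theta)$.  By the symmetries of $D_k$, the coefficients are real and even in
$\theta$.

The first lemma, which rests on a standard identity of contact geometry,
produces cancellation in~(\ref{eq:ratio}).

\begin{lemma} \label{lemma:divide}
For all small $(\tau, \theta)$ and all $s \neq 0$, we have $m_0(s) \leq m_1(s)
\leq m_2(s)$.
\end{lemma}

\begin{proof}
Write $\iota = \iota_{X_\tau}$ and $P = \nabla\iota + \iota\nabla$.  Then $P$
commutes with $\nabla$, $\iota$ and $\alpha_\tau \wedge{}$, and it restricts
to $P_k$ on the $k$-forms killed by $\iota$.  For such a form $u$, put
\[
\delta u = \nabla u - \alpha_\tau \wedge Pu.
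\]
We have $\iota\,\delta u = 0$ and $P\delta = \delta P$.  Differential
operators do not enlarge wavefront sets, so $\delta$ maps resonant states of
$P_k$ at $s$ to resonant states of $P_{k + 1}$ at $s$.  From $\nabla^2 = 0$ we
get
\[
\delta^2 u = - d\alpha_\tau \wedge Pu.
\]
Now $P$ is invertible on the resonant states at $s \neq 0$.  Also,
$d\alpha_\tau \wedge{}$ is injective on $\Lambda^0\xi^*$ and $\Lambda^1\xi^*$,
because $d\alpha_\tau$ is symplectic on the rank $4$ bundle $\xi$.  Hence
$\delta$ is injective on these states for $k = 0, 1$.
\done
\end{proof}

Next we vary the character alone.

\begin{lemma} \label{lemma:hyperbolic}
For $\tau = 0$ and small $\theta$,
\[
q_0 = s + \varepsilon,
\qquad
q_1 = (s + \varepsilon)^2,
\qquad
q_2 = (s + \varepsilon)^2 (s^2 - \varepsilon^2).
\]
\end{lemma}

\begin{proof}
We may assume that $\theta \neq 0$, so that $\varepsilon > 0$.  The
eigenvalues of $\Phi_\gamma$ are $p^{\pm 1}$ and $\bar{p}^{\pm 1}$, so
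\[
w_0 := \frac{1}{|\det(I - \Phi_\gamma)|} = \frac{|p|^2}{|1 - p|^4}.
\]
The number of closed geodesics of length at most $L$ is $O(e^{2L})$.  Hence if
$w = O(|p|^3)$ then $D[w]$ is holomorphic and nowhere zero on
$\operatorname{Re} s > -1$, and in particular on the disc.

Since $w_0 = |p|^2 |1 - p|^{-2} + O(|p|^3)$, the functions $D_0(s)$ and $Z(s +
2)$ have the same zeros in the disc.  By Fact~\ref{fact:selberg},
$-\varepsilon$ is one of them.  So $q_0 = s + \varepsilon$.

The oriented planes normal to the geodesics form a Hermitian line bundle on
$M$, to which the flow lifts by parallel transport.  Applying
Fact~\ref{fact:entire} to its powers shows that $F_n = D[e^{in\phi_\gamma}
w_0]$ is entire for each integer $n$.  A geodesic and its reverse have the
same complex length, so $F_{-n}(s) = \overline{F_n(\bar{s})}$.  Now
\[
\tr\Phi_\gamma = (e^{\ell_\gamma} + e^{-\ell_\gamma})
(e^{i\phi_\gamma} + e^{-i\phi_\gamma}),
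\]
which gives
\[
D_1(s) = G(s)\, \overline{G(\bar{s})},
\qquad \text{where} \quad
G(s) = F_1(s - 1)\, F_1(s + 1).
\]
Thus every real zero of $D_1$ has even order.  By Lemma~\ref{lemma:divide},
$-\varepsilon$ is such a zero.  So $q_1 = (s + \varepsilon)^2$.

Finally,
\begin{align*}
(\tr\Lambda^2\Phi_\gamma - \tr\Phi_\gamma)\, w_0
&= \frac{1 + 2|p|^2 + p^2 + \bar{p}^2 + |p|^4 - (p + \bar{p})(1 + |p|^2)}
{|1 - p|^4} \\
&= \frac{1}{|1 - p|^2}
+ (1 + e^{2i\phi_\gamma} + e^{-2i\phi_\gamma})\, w_0 + O(|p|^3).
\end{align*}
So on the disc, $D_2/D_1$ is equal to $Z D_0 F_2 F_{-2}$ times a nowhere zero
holomorphic function.  It is therefore holomorphic, with $4 - 2 = 2$ zeros.
The factor $Z$ vanishes at $\varepsilon$ and the factor $D_0$ at
$-\varepsilon$, so $q_2/q_1 = s^2 - \varepsilon^2$.
\done
\end{proof}

Now we vary the metric alone.  Identity~(\ref{eq:variation}) below is taken
from~\cite{CDDP}; we include its derivation in our notation.

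\begin{lemma} \label{lemma:speed}
For $\theta = 0$, the sum of the roots of $q_1$ has nonzero derivative with
respect to $\tau$ at $\tau = 0$.
\end{lemma}

\begin{proof}
The sum of the roots is $-\tr(P_1\Pi_1)$.  Let $Y = \partial_\tau
X_\tau|_{\tau = 0}$.  Since $\Pi_1 (\partial_\tau \Pi_1) \Pi_1 = 0$, the
derivative in question is minus the trace of $\Pi_1\Lie_Y$ on $\Res$.  We
compute this trace using the pairing.

Let $u \in \Res$.  The $5$-form $d\alpha^2 \wedge u$ is killed by $\iota_X$,
so it is zero.  The $4$-form $d\alpha \wedge du$ is killed by $\iota_X$ and
$\Lie_X$, so it is $d\alpha^2$ times a resonant state of $P_0$ at $0$, that
is, times a constant.  The constant is zero, since $\int \alpha \wedge d\alpha
\wedge du = \int d\alpha^2 \wedge u = 0$.  Thus $d\alpha \wedge du = 0$.  The
same reasoning applies to $u_* \in \Res_*$, and shows that $\alpha \wedge
d\alpha \wedge u_*$ is closed.

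Differentiating $\iota_{X_\tau} d\alpha_\tau = 0$ gives $\iota_Y d\alpha = db -
(Xb)\alpha$.  Contracting $d\alpha \wedge du = 0$ with $Y$ gives $d\alpha
\wedge \iota_Y du = -\iota_Y d\alpha \wedge du$.  In $\Lie_Y u = \iota_Y du +
d\iota_Y u$, the exact term pairs to zero with $u_*$.  So by Stokes' theorem,
\begin{equation} \label{eq:variation}
\pair{\Lie_Y u}{u_*}
= - \int_M \alpha \wedge db \wedge du \wedge u_*
= \int_M b\, \alpha \wedge du \wedge du_*.
\end{equation}

We claim that the two lines of closed forms pair nontrivially.  Put $h =
\omega(X)$, and take means with respect to $\alpha \wedge d\alpha^2$.  The
function $h$ is odd on each fibre, so it has mean zero.  The regular parts at
$0$ of the forward and backward resolvents therefore give distributions $f$
and $f_*$, with wavefront sets in $E_u^*$ and $E_s^*$ respectively, such that
$Xf = Xf_* = -h$.  The closed lines are spanned by $z = \omega + df$ and $z_* =
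\omega + df_*$.  Since $\alpha \wedge d\alpha \wedge z$ is closed,
\[
\pair{z}{z_*}
= \int_M \alpha \wedge d\alpha \wedge df \wedge \omega
= \int_M f\, d\alpha^2 \wedge \omega
= \int_M f h\, \alpha \wedge d\alpha^2.
\]
To evaluate this, let $v_\theta$ be the resonant state of $P_0(0, \theta)$ at
$-\varepsilon$ with mean $1$.  It is smooth in $\theta$, with $v_0 = 1$, and
\[
(X + i\theta h - \varepsilon)\, v_\theta = 0.
\]
Differentiating at $\theta = 0$ shows that $\partial_\theta v_\theta|_{\theta =
0}$ differs from $if$ by a constant.  Taking the mean of the equation then
gives
\[
\varepsilon = i\theta \mean(h v_\theta) = -\theta^2 \mean(fh) + O(\theta^3).
\]
So $\mean(fh) = -c \neq 0$ by~(\ref{eq:epsilon}), proving the claim.

We can therefore choose bases $z, u$ of $\Res$ and $z_*, u_*$ of $\Res_*$ with
$\pair{z}{u_*} = \pair{u}{z_*} = 0$ and $\pair{u}{u_*} = 1$.  Neither $u$ nor
$u_*$ is closed.  By~(\ref{eq:variation}), the trace of $\Pi_1\Lie_Y$ is
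\[
\frac{\pair{\Lie_Y z}{z_*}}{\pair{z}{z_*}} + \pair{\Lie_Y u}{u_*}
= \int_M b\, \alpha \wedge du \wedge du_*,
\]
which is nonzero by Fact~\ref{fact:cddp}(b).
\done
\end{proof}

We now let both parameters vary.  We will repeatedly use the fact that a
smooth function of $(\tau, \theta)$ that is even in $\theta$ and zero when
$\theta = 0$ is $\theta^2$ times a smooth function.

\begin{propn} \label{propn:form}
On some rectangle $|\tau| < \tau_0$, $|\theta| < \theta_0$, there are smooth
real functions $s_0$, $s_1$, $A$, $B$ of $(\tau, \theta)$, even in $\theta$,
such that
\[
q_0 = s - s_0,
\qquad
q_1 = q_0 \cdot (s - s_1),
\qquad
q_2 = q_1 \cdot (s^2 + As + B).
\]
On the disc,
\begin{equation} \label{eq:form}
\zeta_{\tau, \theta}(s)
= U_{\tau, \theta}(s)\, \frac{(s - s_0)(s^2 + As + B)}{s - s_1},
\end{equation}
where $U_{\tau, \theta}$ is holomorphic and nowhere zero, and $U_{\tau,
\theta}(0)$ is continuous in $\tau$ for each $\theta$.  Moreover:
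\begin{enumerate}
\item[(a)] $s_0 \neq 0$ whenever $\theta \neq 0$;
\item[(b)] the zero set of $s_1$ is the graph of a smooth function $\tau =
\tau_*(\theta)$, and $\tau_*(\theta) = \kappa\theta^2 + O(\theta^4)$ for some
$\kappa \neq 0$;
\item[(c)] when $\tau = 0$, we have $s_0 = s_1 = -\varepsilon$, $A = 0$ and $B
= -\varepsilon^2$;
\item[(d)] when $\theta = 0$, we have $s_0 = A = B = 0$.
\end{enumerate}
\end{propn}

\begin{proof}
Define $s_0$ by $q_0 = s - s_0$.  Constants are resonant states when $\theta =
0$, so $s_0(\tau, 0) = 0$.  Hence $s_0/\theta^2$ is smooth.  Its value at the
origin is $-c$, by Lemma~\ref{lemma:hyperbolic}, and this gives~(a).

By~(a) and Lemma~\ref{lemma:divide}, $q_0$ divides $q_1$ when $\theta \neq 0$.
The quotient and remainder on division by a monic polynomial depend smoothly
on the coefficients, so $q_0$ always divides $q_1$.  This defines $s_1$.  By
Lemma~\ref{lemma:speed}, the number $a = \partial_\tau s_1(0, 0)$ is nonzero,
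and by Lemma~\ref{lemma:hyperbolic}, $s_1(0, \theta) = -\varepsilon$.  The
implicit function theorem now gives~(b), with $\kappa = c/a$.

By (a) and~(b), $q_1(0) \neq 0$ on a dense subset of the rectangle.  There
$q_1$ divides $q_2$, by Lemma~\ref{lemma:divide}, so it does so everywhere.
This defines $A$ and $B$, and (c) is Lemma~\ref{lemma:hyperbolic}.

Equation~(\ref{eq:form}) follows from~(\ref{eq:ratio}).  By
Fact~\ref{fact:dgrs}(a), the restriction of $U_{\tau, \theta}$ to the boundary
of the disc is continuous in $\tau$.  By Cauchy's formula, so is $U_{\tau,
\theta}(0)$.

For~(d), let $\theta = 0$ and let $\tau \neq 0$ be small.  By
Fact~\ref{fact:cddp}(b), the right-hand side of~(\ref{eq:form}) vanishes to
order $3$ at $0$.  Its numerator is a monic cubic, and so must be $s^3$.  The
case $\tau = 0$ is contained in~(c).
\done
\end{proof}

\section{Positive results}
\label{sec:positive}

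We check that Fried's conjecture applies to our characters, and prove that it
holds wherever the denominator of~(\ref{eq:form}) is nonzero at the origin.
The proof also expresses the unknown factor $U_{\tau, \theta}(0)$ in terms of
the torsion, which is what we will need in \S\ref{sec:negative}.

\begin{lemma} \label{lemma:acyclic}
For all small $\theta \neq 0$, the character $\chi_\theta$ is acyclic.
\end{lemma}

\begin{proof}
Since $\lambda(\theta) > 0$, we have $H^0(\Sigma; \chi_\theta) = 0$.  Since
$b_1(\Sigma) = 1$, the Hodge Laplacian of $\nabla$ on $1$-forms has exactly
one eigenvalue near $0$, counted with multiplicity.  Applying $\nabla$ to the
lowest eigenfunction of $\Delta_\theta$ shows that this eigenvalue is
$\lambda(\theta)$.  So $H^1(\Sigma; \chi_\theta) = 0$.  The same holds for
$\chi_{-\theta}$, so $H^2$ and $H^3$ vanish by Poincar\'e duality.  The Gysin
sequence of the sphere bundle $M \to \Sigma$ now gives $H^*(M; \chi_\theta) =
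0$.
\done
\end{proof}

\begin{thm} \label{thm:positive}
After shrinking the rectangle, we have $B = s_1 K$ for a smooth function $K$
satisfying $K \geq c\,\theta^2/2$.  Whenever $\theta \neq 0$,
\begin{equation} \label{eq:conserved}
|U_{\tau, \theta}(0)\, s_0\, K| = T(\chi_\theta).
\end{equation}
In particular, $|\zeta_{\tau, \theta}(0)| = T(\chi_\theta)$ whenever $\theta
\neq 0$ and $\tau \neq \tau_*(\theta)$.
\end{thm}

\begin{proof}
Fix a small $\theta \neq 0$, and note that $\tau_* = \tau_*(\theta)$ is
nonzero.  For $\tau \neq \tau_*$, put
\[
y(\tau) = \zeta_{\tau, \theta}(0) = U_{\tau, \theta}(0)\, \frac{s_0 B}{s_1}.
\]
This is continuous in $\tau$.  By Lemma~\ref{lemma:acyclic} and Fried's
theorem for the hyperbolic metric, $|y(0)| = T(\chi_\theta) \neq 0$.  At any
point where $y \neq 0$, the numbers $s_0$, $s_1$ and $B$ are all nonzero, so
$0$ is not a resonance of any $P_k$.  By Fact~\ref{fact:dgrs}(b), $y$ is
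constant near such a point.

The set on which $y = y(0)$ is therefore open and closed in $(-\tau_0, \tau_0)
\setminus \{\tau_*\}$, and contains the component of $0$.  On that component,
\[
U_{\tau, \theta}(0)\, s_0\, B = y(0)\, s_1.
\]
Let $\tau \to \tau_*$.  Then $s_1 \to 0$, while $U_{\tau, \theta}(0)\, s_0$
has a nonzero limit.  So $B(\tau_*, \theta) = 0$.

Together with Proposition~\ref{propn:form}(d), this shows that $B$ vanishes on
the whole zero set of $s_1$.  Since $(s_1, \theta)$ is a coordinate system
near the origin, $B = s_1 K$ for a smooth function $K$, even in $\theta$.
Parts (c) and~(d) of the Proposition give $K(0, \theta) = \varepsilon$ and
$K(\tau, 0) = 0$.  So $K/\theta^2$ is smooth, with value $c$ at the origin.
Shrink the rectangle so that $K \geq c\,\theta^2/2$ on it, and so that it
still contains the graph of $\tau_*$.

Again fix $\theta \neq 0$.  The function $\tau \mapsto U_{\tau, \theta}(0)\,
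s_0 K$ is continuous and nowhere zero on the whole interval $(-\tau_0,
\tau_0)$.  Away from $\tau_*$ it is equal to $y$, and so is locally constant
there.  Hence it is constant, with value $y(0)$.
\done
\end{proof}

\section{Negative results}
\label{sec:negative}

It remains to see what happens on the curve $\tau = \tau_*(\theta)$.  As for
the matrix $N_0$ of the Introduction, the constant terms of numerator and
denominator both vanish, and the value is read off from the next coefficients.
The torsion is governed by $K$, but the value of $\zeta$ is governed by $A$,
which is much smaller.

\begin{thm} \label{thm:main}
Let $(\Sigma, g)$ be a closed connected oriented hyperbolic $3$-manifold with
$b_1(\Sigma) = 1$, and let $b$ belong to the dense open set $\mathcal{O}$.
There is a constant $C$ such that for all small $\theta \neq 0$, the character
$\chi_\theta$ is acyclic, the metric $g_{\tau_*(\theta)}$ is negatively
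curved, and their zeta function is holomorphic at $0$ with
\[
|\zeta_{\tau_*(\theta), \theta}(0)| \leq C\theta^2\, T(\chi_\theta).
\]
In particular, Fried's conjecture is false.
\end{thm}

\begin{proof}
Acyclicity is Lemma~\ref{lemma:acyclic}, and the curvature is negative because
$\tau_*(\theta) \to 0$ as $\theta \to 0$.  Put $\tau = \tau_*(\theta)$.  Then
$s_1 = 0$ and $B = s_1 K = 0$, so~(\ref{eq:form}) becomes
\[
\zeta_{\tau, \theta}(s) = U_{\tau, \theta}(s)\, (s - s_0)(s + A).
\]
This is holomorphic at $0$, and by~(\ref{eq:conserved}),
\begin{equation} \label{eq:defect}
\frac{|\zeta_{\tau, \theta}(0)|}{T(\chi_\theta)}
= \frac{|U_{\tau, \theta}(0)\, s_0\, A|}{|U_{\tau, \theta}(0)\, s_0\, K|}
= \frac{|A|}{K}.
\end{equation}
By Proposition~\ref{propn:form}, the function $A$ is even in $\theta$ and
vanishes on both coordinate axes.  It is therefore $\tau\theta^2$ times a
smooth function.  Since $\tau_*(\theta) = O(\theta^2)$, we have $A =
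O(\theta^4)$ along the curve.  But $K \geq c\,\theta^2/2$, so the
ratio~(\ref{eq:defect}) is $O(\theta^2)$.

For the last statement we need one such $\Sigma$.  On a closed oriented
surface of genus at least $2$, every symplectic automorphism of the first
integral homology is induced by a pseudo-Anosov map~\cite{Pa}.  Choose an
automorphism that does not have $1$ as an eigenvalue.  The mapping torus then
has first Betti number $1$, and it is hyperbolic by Thurston's
theorem~\cite{Ot}.
\done
\end{proof}

The conjecture is not rescued by assuming analyticity, pinched curvature or
finite holonomy.

\begin{cor} \label{cor:analytic}
Let $(\Sigma, g)$ be as in Theorem~\ref{thm:main}.  There are negatively
curved real-analytic metrics $g^{(n)}$, converging to $g$ in $C^\infty$, and
acyclic characters $\chi^{(n)}$ of finite order, whose zeta functions
$\zeta^{(n)}$ are holomorphic at $0$ and satisfy
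\[
|\zeta^{(n)}(0)| \big/ T(\chi^{(n)}) \to 0
\quad \text{as } n \to \infty.
\]
\end{cor}

\begin{proof}
Finite sums of eigenfunctions of the Laplacian of $g$ are real-analytic and
dense in $C^\infty(\Sigma; \reals)$, so we may choose $b \in \mathcal{O}$ to be
real-analytic.  Take $\theta = 2\pi/n$ for large $n$.  Since $\omega$ has
integer periods, $\chi_\theta$ has finite order.
\done
\end{proof}

The geodesic flows of these metrics are real-analytic contact flows, so the
proposals of both~\cite{F87} and~\cite{F95} fail.  We finish with three
further consequences.

\begin{example}
No other topological invariant can take the place of $T$ in~(\ref{eq:fried}).
Indeed, fix a small $\theta \neq 0$.  By Theorems~\ref{thm:positive}
and~\ref{thm:main}, the function $\tau \mapsto |\zeta_{\tau, \theta}(0)|$
takes two different values, although the manifold and the character do not
change.  The same family shows that in Fact~\ref{fact:dgrs}(b), the hypothesis
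on resonances cannot be replaced by acyclicity.
\end{example}

\begin{example}
Fried worked in~\cite{F86} with orthogonal representations, and the conjecture
fails for those too.  Regard $\chi_\theta$ as a representation in $SO(2)$.
Its complexification is $\chi_\theta \oplus \chi_{-\theta}$, so its zeta
function is $\zeta_{\tau, \theta}^2$ and its torsion is $T(\chi_\theta)^2$.
On the curve $\tau = \tau_*(\theta)$, the ratio of the value at $0$ to the
torsion is $O(\theta^4)$.
\end{example}

\begin{example}
By~\cite{DGRS}, for each acyclic unitary representation there is a
neighbourhood of $g$ on which~(\ref{eq:fried}) holds.
Corollary~\ref{cor:analytic} shows that no single neighbourhood serves for all
of them.  For $\chi_\theta$, the formula already fails at distance
$O(\theta^2)$ from $g$.
\end{example}

The argument does not decide whether $A$ can be exactly zero at a point of the
curve with $\theta \neq 0$.  At such a point, the zeta function of an acyclic
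unitary character would vanish at the origin.

\end{document}
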